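\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{tm}{Theorem}
\newtheorem{crrr}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\wt}{\widetilde}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PML}{\mathcal{PML}}

\title{Some knots whose cables have small slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Khovanov homology detects the minimal genus of an orientable
surface in a nonorientable handlebody. As an application, we find knots of
arbitrarily large slice genus whose \((2,1)\) cables have slice genus at most
two. We also show that the minimal genus problem has the same answer in an
irreducible three-manifold, orientable or not, as in its orientable
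\(I\)--bundle.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Ras15}, Rasmussen constructed a family of spectral sequences which
start at the HOMFLY homology of Khovanov and Rozansky \cite{KR} and generalize
Lee's sequence \cite{Lee} for Khovanov homology \cite{Kh}. Behind this work was
the proposal of \cite{DGR} that these homologies and knot Floer homology are
aspects of a single theory. The most visible geometric evidence for the proposal
is the resemblance between the invariant \(s\) \cite{Ras10}, which is read off
from Lee's sequence, and the Ozsv\'ath--Szab\'o invariant \(\tau\) \cite{OS}.
Hedden and Ording \cite{HO} showed that \(s\neq 2\tau\) in general, and one would
like to know what the difference means. In this paper, we describe a setting in
which it has a simple meaning: \(s\) measures the genus of \emph{one-sided}
surfaces in three-manifolds, and \(\tau\) does not. This leads to an unexpected
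fact about the slice genus.

We write \(g_4(K)\) for the smooth slice genus of a knot \(K\subset S^3\), and
\(K_{p,q}\) for the cable of \(K\) which winds \(p\) times in the longitudinal
direction. By a classical theorem of Schubert, the Seifert genus of \(K_{p,1}\) is
\(p\) times that of \(K\). Taking parallel copies of a surface gives
\(g_4(K_{p,1})\leq p\,g_4(K)\), and Hedden's inequality \cite{Hedden}
\begin{equation}\label{Eq:Hedden}
p\,\tau(K)\leq\tau(K_{p,1})\leq p\,\tau(K)+p-1
\end{equation}
shows that this is nearly sharp whenever \(\tau\) detects \(g_4(K)\). It is natural
to guess that cabling can at least never make the slice genus smaller. In fact,
the slice genus of the cable gives no upper bound for that of the companion.

\begin{tm}\label{Thm:Cable}
For each \(n\geq 1\), there is a knot \(K=K(n)\) with
\[
|s(K)|=2g_4(K)\geq 2n\qquad\text{and}\qquad g_4(K_{2,1})\leq 2.
\]
More generally, \(g_4(K_{p,1})\leq p\) for every even \(p>0\), while
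\(g_4(K_{p,1})\geq n\) for every odd \(p\) with \(0<p\leq n\).
\end{tm}

\noindent
To our knowledge, no knot with \(g_4(K_{p,1})<g_4(K)\) was known before. By
\eqref{Eq:Hedden}, these knots all have \(|\tau(K)|\leq 1\). Since
\(|s(K_{2,1})|\leq 4\), the invariant \(s\) satisfies no analog of
\eqref{Eq:Hedden}, even approximately. (For the dependence of \(s(K_{p,q})\) on
\(q\), see \cite{VC,LZ}.)

Two patterns with the same winding number cobound a surface in
\(S^1\times D^2\times I\), so the slice genera of the corresponding satellites
differ by a bounded amount. Thus we have

\begin{crrr}\label{Cor:Pattern}
Let \(P\) be a knot in the solid torus. The slice genera of the satellites
\(P(K(n))\) are bounded if and only if the winding number of \(P\) is even.
\end{crrr}

\noindent
Cochran and Harvey \cite{CH} studied satellite operators as maps of the
concordance group with the slice genus metric. They showed that operators of
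winding number \(\pm1\) are quasi-isometries, and that those of winding number
\(0\) are bounded. The corollary says that no operator of even winding number is a
quasi-isometric embedding.

Theorem~\ref{Thm:Cable} comes from an exact formula for the slice genus of a large
class of links. Let \(V\) be a three-dimensional handlebody, \emph{not necessarily
orientable}, and let \(\gamma\subset\partial V\) be an oriented closed
one-manifold which is null-homologous in \(V\). We denote by \(\chi_V(\gamma)\)
the largest Euler characteristic of an oriented, properly embedded surface in
\(V\) which has boundary \(\gamma\) and no closed components. For a link \(L\),
the number \(\chi_4(L)\) is defined in the same way using smooth surfaces in
\(B^4\). If we replace each handle of \(V\) by a ribbon with \(k\) full twists,
adding a half twist when the handle is nonorientable, then \(\gamma\) becomes a
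link \(L_k(\gamma)\subset S^3\).

\begin{tm}\label{Thm:Genus}
For all sufficiently large \(k\), \(\chi_4(L_k(\gamma))=\chi_V(\gamma)\). If
\(\gamma\) is connected, then \(s(L_k(\gamma))=\chi_V(\gamma)-1\) as well, over any
field of coefficients.
\end{tm}

When \(V\) is orientable, \(\chi_V\) is essentially the Thurston norm, and it is
linear under taking parallel copies. When \(V\) is nonorientable, an oriented
surface can be one-sided, and linearity fails badly. We will find curves for which
\(-\chi_V(\gamma)\) is as large as we like, although two parallel copies of
\(\gamma\) bound a twice-punctured torus.

The same method applies to other three-manifolds. Any three-manifold \(Y\) is the
zero section of a unique \(I\)--bundle whose total space is orientable. For a
closed orientable surface \(F\), let \(\chi_-(F)\) be the sum of \(-\chi\) over the
components of \(F\) which are not spheres.

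\begin{tm}\label{Thm:Bundle}
Let \(Y\) be a compact, connected, irreducible three-manifold, and let \(X\) be the
\(I\)--bundle over \(Y\) with orientable total space. If \(\Sigma\subset X\) is a
smoothly embedded closed oriented surface, there is an embedded closed oriented
surface \(F\subset Y\) in the same integral homology class with
\(\chi_-(F)\leq\chi_-(\Sigma)\).
\end{tm}

\noindent
For orientable \(Y\), this follows from Gabai's theorem \cite{Gabai} that the
singular and embedded Thurston norms agree; see also \cite{Kron}. For
nonorientable \(Y\), the minimal complexity of a class \(\alpha\) can be
arbitrarily large while that of \(2\alpha\) is at most \(4\). So in this case the
theorem cannot be deduced from any lower bound which is homogeneous in \(\alpha\),
such as an adjunction inequality.

The tools we use have been developed by many people. Rozansky \cite{Roz} showed
that the Khovanov complex of a highly twisted ribbon approximates Hochschild
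homology, and Willis \cite{Willis} extended this to several ribbons.
Section~\ref{Sec:Twist} reproves the part of their work that we need. Manolescu,
Marengon, Sarkar, and Willis \cite{MMSW} used it to bound the genus of surfaces in
\(\natural(S^1\times B^3)\). The idea that the top homology group is a skein module
spanned by surfaces appears in \cite{MWW,HRW}, building on \cite{AF}, and the sum
over orientations in the proof of Theorem~\ref{Thm:Bundle} is modeled on work of
Ren and Willis \cite{RW}. Our estimate for \(\chi_V\) adapts arguments of Hartshorn
\cite{Hartshorn}, Hempel \cite{Hempel}, and Kobayashi \cite{Kob}. Finally,
Theorem~\ref{Thm:Cable} has an algebraic precursor: Bartholdi, Fialkovski, and
Ivanov \cite{BFI} found an element of a free group whose commutator length
decreases when it is squared. What is new here is the use of nonorientable
handlebodies, and the consequences for knots.

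Two natural questions are not settled by our results. We do not know whether a knot
whose \((2,1)\) cable is slice must itself be slice (compare \cite{DKMPS}). We also
work only with the \(sl(2)\) theory, and have not proved Theorem~\ref{Thm:Genus}
for the invariants derived from \(sl(N)\) homology with \(N>2\).

\vskip0.05in
Here is the plan of the paper. Section~\ref{Sec:Defs} defines the links
\(L_k(\gamma)\) and recalls what we need from Khovanov homology.
Section~\ref{Sec:Twist} studies the complex of a single twisted ribbon. We prove
Theorems~\ref{Thm:Genus} and \ref{Thm:Bundle} in sections~\ref{Sec:Genus} and
\ref{Sec:Bundle}. The knots of Theorem~\ref{Thm:Cable} are constructed in
section~\ref{Sec:Examples}.

\section{Definitions}\label{Sec:Defs}

\subsection{Handlebodies and links}\label{SubSec:Links}
A \emph{handlebody} \(V\) is obtained from \(B^3\) by choosing disjoint disks
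\(D_1^\pm,\ldots,D_g^\pm\subset S^2\) and identifying them in pairs by
diffeomorphisms \(f_i:D_i^+\to D_i^-\). The \(i\)th handle is \emph{orientable} if
\(f_i\) reverses the orientations inherited from \(S^2\), and \emph{nonorientable}
otherwise. The image of \(D_i^\pm\) is a two-sided disk \(D_i\subset V\).

Let \(\gamma\subset\partial V\) be an oriented closed one-manifold which is
transverse to the \(\partial D_i\) and null-homologous in \(V\). Then \(\gamma\)
crosses \(\partial D_i\) in \(2n_i\) points, \(n_i\) in each direction. In general,
we say that an orientation of a family of parallel strands is \emph{balanced} if
half of them point each way.

We draw \(\gamma\) as a crossingless diagram in the complement of the disks
\(D_i^\pm\) in \(S^2\). Choose an arc \(J_i^+\subset\partial D_i^+\) which contains
all \(2n_i\) endpoints, and put \(J_i^-=f_i(J_i^+)\). Next, choose disjoint embedded
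paths in \(S^2\) from \(J_i^+\) to \(J_i^-\). The \(i\)th path should begin by
crossing \(D_i^+\), end by crossing \(D_i^-\), and otherwise avoid the disks. Thicken
it to a flat ribbon which passes over the rest of the diagram, and join the endpoints
on \(J_i^+\) to those on \(J_i^-\) by \(2n_i\) parallel strands in this ribbon.

\begin{defn}
\(L_k(\gamma)\) is the oriented link obtained by inserting right-handed half twists at
the start of each ribbon: \(2k\) of them if the handle is orientable, and \(2k+1\) if
it is not.
\end{defn}

\noindent
The parity ensures that endpoints are joined as prescribed by \(f_i\). The link depends
on the choice of ribbons, which we fix once and for all.

Let \(W\) be the \(I\)--bundle over \(V\) with orientable total space. We view \(V\) as
its zero section, so that \(\gamma\subset\partial W\).

\begin{lem}\label{Lem:Embed}
For every \(k\), a smooth surface in \(W\) with boundary \(\gamma\) gives rise to a
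diffeomorphic surface in \(B^4\) with boundary \(L_k(\gamma)\). In particular,
\(\chi_V(\gamma)\leq\chi_4(L_k(\gamma))\).
\end{lem}

\begin{proof}
\(W\) is obtained from \(B^3\times[-1,1]\) by identifying the balls
\(D_i^\pm\times[-1,1]\). The gluing map is \(f_i\times 1\) for an orientable handle and
\(f_i\times(-1)\) for a nonorientable one. This is a Kirby diagram for
\(\natural^g(S^1\times B^3)\), in which \(\gamma\) lies in the plane of the page. In the
first case, the gluing map is the usual reflection. In the second, it differs from this
reflection by a rotation through the angle \(\pi\) about the direction of the ribbon. We
are free to change either map by \(k\) full rotations.

Now pass to dotted circle notation \cite[\S5.4]{GS}, using the ribbons to bring the two
balls of each pair together. Then \(\gamma\) becomes \(L_k(\gamma)\), with a dotted
circle around each ribbon. This identifies \(W\) with the exterior of \(g\) standard
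disks in \(B^4\), and \(\gamma\) with \(L_k(\gamma)\).
\end{proof}

If \(\gamma\) is connected, it crosses each \(\partial D_i\) an even number of times, so
it is two-sided in \(\partial V\). We write \(p\gamma\) for \(p\) parallel, coherently
oriented copies of \(\gamma\), and use the same ribbons for \(p\gamma\) as for
\(\gamma\).

\begin{lem}\label{Lem:Framing}
If \(\gamma\) is connected and \(K=L_k(\gamma)\), then \(L_k(p\gamma)=K_{p,0}\).
\end{lem}

\begin{proof}
An annular neighborhood of \(\gamma\) is carried to an embedded annulus in \(S^3\), so
\(L_k(p\gamma)\) consists of \(p\) parallel copies of \(K\). We must check that two
copies \(K'\) and \(K''\) have linking number \(0\). Where a ribbon passes over an arc
of one copy, the strands of the other copy in the ribbon are balanced, so the signs of
these crossings cancel. In a half twist, each strand of \(K'\) crosses each strand of
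\(K''\) once. If the directions of the strands are \(\epsilon_a=\pm1\), the sum of the
signs is \(\sum_{a,b}\epsilon_a\epsilon_b=0\).
\end{proof}

\subsection{States}\label{SubSec:States}
A \emph{state} \(\sigma\) of \(\gamma\) is a choice, for each \(i\), of a crossingless
matching \(m_i\subset D_i\) of the \(2n_i\) points of \(\gamma\cap\partial D_i\). The
matching need not respect orientations. Filling both \(D_i^+\) and \(D_i^-\) with
\(m_i\), we get a union of circles \(O_\sigma\subset S^2\). These circles bound disjoint
disks in \(B^3\), which are glued along the arcs of the \(m_i\) to form a properly
embedded surface
\[
F_\sigma\subset V,\qquad\partial F_\sigma=\gamma.
\]
This \emph{state surface} has no closed components. It may be nonorientable.

The state also determines a movie from the empty diagram to \(L_k(\gamma)\). We begin
with the births of the circles of \(O_\sigma\). We then drag the matching in \(D_i^-\)
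along the ribbon and through its twists until it faces the matching in \(D_i^+\).
Finally, we join the two by \(n_i\) saddles. The surface traced out is homeomorphic to
\(F_\sigma\) relative to its boundary.

\subsection{The Bar-Natan complex}\label{SubSec:BN}
Fix a field \(\F\), and let \(R=\F[h]\). To an oriented tangle diagram \(T\), Bar-Natan
\cite{BN05} assigns a bounded complex \(C(T)\) of crossingless tangles and dotted
cobordisms. We use the local relations for the Frobenius algebra \(R[x]/(x^2-hx)\), and
the grading conventions of \cite{Kh}. Thus the differential raises the homological
degree, and the resolution in which every crossing gets the \(0\)--smoothing lies in
degree \(-n_-\), where \(n_\pm\) are the numbers of positive and negative crossings.
Both \(h\) and the dot have \(q\)--degree \(-2\). The word ``degree'' by itself will
always mean homological degree. If \(T=L\) is a link, we get a complex of
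\(R\)--modules, whose homology is denoted by \(H^*(L)\).

By delooping \cite{BN07}, we may assume that the chain objects of any complex are direct
sums of \(q\)--shifted crossingless tangles without circles. We call these summands the
\emph{terms} of the complex. The following properties are standard.

\begin{enumerate}
\item \(C(T)\) is compatible with gluing, and its homotopy type is an isotopy invariant.
It depends on the orientation of \(T\) only through \(n_+\) and \(n_-\).
\item If \(Z\) is crossingless, \(\Hom(Z,C(T))\) is the complex of the link diagram
obtained by closing \(T\) with the reflection of \(Z\), up to a \(q\)--shift. Here the
homological degree is normalized using \(n_-(T)\).
\item If the identity of a term \(Z\) factors through a direct sum of terms, one of the
components of the map to \(Z\) is an isomorphism. If a component of a differential is an
isomorphism, the two terms it joins can be cancelled without changing the homotopy type.
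\item Suppose a complex has a finite filtration which splits as a filtration of graded
objects. Then each subquotient can be replaced by a homotopy equivalent complex without
changing the homotopy type of the whole.
\end{enumerate}

\subsection{Lee generators}\label{SubSec:Lee}
A movie of a surface \(\Sigma\) from the empty diagram to a diagram of \(L\), possibly
with dots, defines a homogeneous class \([\Sigma]\in H^*(L)\). Suppose \(\Sigma\) has
\(d\) dots, and has an orientation whose boundary gives the same values of \(n_\pm\) as
the orientation of \(L\). Then \([\Sigma]\) lies in \(H^0(L)\) and has \(q\)--degree
\(\chi(\Sigma)-2d\).

\begin{lem}[\cite{Lee,Ras10,Turner,MTV,BNM}]\label{Lem:Lee}
\(H^*(L)\otimes R[h^{-1}]\) is free, with a homogeneous basis \(\{z_o\}\) indexed by the
orientations \(o\) of \(L\). If \(\Sigma\) has no dots and no closed components, the image
of \([\Sigma]\) in this module is
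\[
\sum_\omega u_\omega\,z_{\partial\omega},
\]
where \(\omega\) runs over the orientations of \(\Sigma\) and each \(u_\omega\) is a unit.
Adding a dot to a component deletes the summands in which that component has one of its
two orientations, and multiplies the others by \(h\).
\end{lem}

\noindent\textbf{Remark:} If \(\Sigma\) is nonorientable, the sum is empty. The usual
proof covers this case. It shows that a saddle takes \(z_o\) to a unit multiple of a basis
element if \(o\) extends over the saddle, and to \(0\) if it does not.

\vskip0.05in
For a knot \(K\), the number \(s(K)+1\) is the largest \(q\)--degree of a homogeneous
element of \(H^0(K)\) which is not \(R\)--torsion.

\section{Twisted Ribbons}\label{Sec:Twist}

In this section, we fix \(n>0\) and study the braid \(\beta\) on \(2n\) strands which
consists of \(2k\) or \(2k+1\) right-handed half twists. We give it a balanced
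orientation. All balanced orientations have the same \(n_\pm\), so \(C(\beta)\) does not
depend on the choice. Tangles are composed from left to right.

\subsection{Through-degree}
The \emph{through-degree} of a crossingless \((2n,2n)\)--tangle is the number of its arcs
which run from the left side to the right side. It is always even.

\begin{lem}\label{Lem:Through}
\(C(\beta)\) is homotopy equivalent to a bounded complex in which every term of positive
through-degree has degree at most \(2n^3+2n-2k\).
\end{lem}

\begin{proof}
Let \(\theta_t\) be the right-handed full twist on an even number \(t\) of strands, with a
balanced orientation. It has \(t^2/2\) negative crossings and at most \(t^2/2\) positive
ones. The identity tangle appears once in \(C(\theta_t)\), in degree \(-t^2/2\). All other
terms have through-degree less than \(t\) and degree at most \(t^2/2\).

A crossingless tangle \(Z\) of through-degree \(t\) factors as \(Z_1Z_2\), where \(Z_1\) is
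a \((2n,t)\)--tangle. A balanced orientation of the \(t\) through strands extends to an
orientation of \(Z_1\) which is balanced on the left, and \(\theta_{2n}Z_1\) is isotopic to
\(Z_1\theta_t\). Therefore
\[
C(\theta_{2n})\,Z\simeq Z_1\,C(\theta_t)\,Z_2.
\]
Using property (4), we see what happens when a complex is multiplied by
\(C(\theta_{2n})\). A term of through-degree \(t\) and degree \(e\) is replaced by one term
of through-degree \(t\) and degree \(e-t^2/2\), together with terms of smaller
through-degree and degree at most \(e+2n^2\).

Start with the complex of the identity or of one half twist, whose terms have degree at
most \(2n^2\), and apply this procedure \(k\) times. If a term of the result has positive
through-degree, then the through-degree dropped at no more than \(n-1\) of the steps
leading to it. At each of the other steps, the degree went down by at least \(2\).
\end{proof}

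\subsection{The top degree}
We think of a crossingless matching \(m\) of \(2n\) points as a tangle with its ends on the
left, and write \(\overline m\) for its reflection. The tangles of through-degree zero are
those of the form \(a\overline b\). Attaching \(n\) saddles to \(m\overline m\) gives the
identity tangle, so after suitable \(q\)--shifts we have a chain map
\[
\iota:P=\bigoplus_m m\overline m\,C(\beta)\longrightarrow C(\beta).
\]
Every orientation of \(m\overline m\beta\) is balanced on \(\beta\), and this tangle is
isotopic to a crossingless one. Thus \(P\) is homotopy equivalent to a sum \(P_0\) of
tangles of through-degree zero, all in degree \(0\). We use the same name for the resulting
map \(\iota:P_0\to C(\beta)\).

\begin{prop}\label{Prop:Top}
Suppose \(k>n^3+n\). Then \(C(\beta)\) is homotopy equivalent to a bounded complex
\[
B=[\,\cdots\to B^{-2}\to B^{-1}\to P_0\,]
\]
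in such a way that \(\iota\) corresponds to the inclusion of \(P_0\). Every term of \(B\) of
positive through-degree has degree at most \(2n^3+2n-2k\).
\end{prop}

\begin{proof}
Let \(Z=a\overline b\). By property (2), \(\Hom(Z,C(\beta))\) is the complex of the link
\(\overline a\beta b\). Any orientation of this link is balanced on \(\beta\), and it is an
unlink, so its homology lies in degree \(0\). Similarly, \(\Hom(Z,P)\) is the sum of the
complexes of the unlinks \(\overline am\sqcup\overline m\beta b\). On the summand with
\(m=a\), the births of the \(n\) circles of \(\overline aa\) cancel the \(n\) saddles. This
gives a right inverse for the map induced by \(\iota\), which is therefore surjective on
homology. If \(Q\) is the mapping cone of \(\iota\), it follows that
\begin{equation}\label{Eq:Vanish}
H^e(\Hom(Z,Q))=0\qquad\text{for all }e\geq0.
\end{equation}

By Lemma~\ref{Lem:Through}, we may assume that the terms of \(Q\) of positive through-degree
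have degree at most \(2n^3+2n-2k<0\). Suppose that the top degree \(e\) of \(Q\) is
nonnegative, and let \(Z\) be a term of \(Q^e\). It has through-degree zero. The inclusion
\(Z\to Q^e\) is a cycle in \(\Hom(Z,Q)\), so by \eqref{Eq:Vanish} it factors through the
differential \(Q^{e-1}\to Q^e\). By property (3), \(Z\) can be cancelled. Repeating this
step, we reduce \(Q\) to a complex supported in negative degrees.

Finally, the exact triangle \(P_0\to C(\beta)\to Q\) shows that \(C(\beta)\) is homotopy
equivalent to a complex with subcomplex \(P_0\) and quotient \(Q\).
\end{proof}

\section{Relation between \(\chi_V\) and \(\chi_4\)}\label{Sec:Genus}

We now put the ribbons together. By a \emph{dotted state surface}, we mean the movie of
section~\ref{SubSec:States}, with dots allowed on its initial disks.

\begin{prop}\label{Prop:Span}
If \(k\) is sufficiently large, \(H^0(L_k(\gamma))\) is spanned over \(R\) by the classes of
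dotted state surfaces. The required size of \(k\) does not depend on \(\F\).
\end{prop}

\begin{proof}
The diagram of \(L_k(\gamma)\) consists of the twist regions \(\beta_i\) and an outer part,
in which the ribbons pass over arcs of \(\gamma\). The number \(c\) of outer crossings is
independent of \(k\). Since the ribbons are balanced, exactly half of these crossings are
negative. Choose \(k\) so that \(2n_i^3+2n_i-2k<-c\) for all \(i\), and replace each
\(C(\beta_i)\) by the complex \(B_i\) of Proposition~\ref{Prop:Top}.

The resulting complex \(C\) is filtered by the sum of the degrees in the \(B_i\). Its
associated graded complex has one summand for each choice of terms \(Z_i\) of the \(B_i\).
This summand is the complex of the outer part with the \(Z_i\) inserted, shifted by the sum
\(e\leq0\) of their degrees. There are two cases.

If some \(Z_i\) has positive through-degree, then \(e<-c\), so the summand is supported in
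negative degrees.

If every \(Z_i\) has through-degree zero, then every ribbon is capped off. Any orientation
of the diagram is balanced on the ribbons, so it also has \(c/2\) negative crossings. The
ribbons can be retracted to give a crossingless diagram, so the homology of the summand lies
in degree \(e\).

Let \(C_0\subset C\) be the subcomplex where \(e=0\). We have shown that \(H^0(C/C_0)=0\), so
\(H^0(C_0)\to H^0(C)\) is surjective. Now \(C_0\) is a direct sum over the states \(\sigma\),
and the homology of the summand for \(\sigma\) is that of the unlink \(O_\sigma\). This group
is spanned by dotted disks. By Proposition~\ref{Prop:Top}, it is mapped to
\(H^0(L_k(\gamma))\) by the isotopy and saddles of section~\ref{SubSec:States}.
\end{proof}

Any orientation of a state surface is balanced on each ribbon, so it gives the same values of
\(n_\pm\) as the orientation of \(\gamma\). Hence an orientable state surface with \(d\) dots
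has \(q\)--degree \(\chi(F_\sigma)-2d\). Since \(h\) has negative \(q\)--degree, we obtain

\begin{cor}\label{Cor:Span}
For \(k\) as above, any element of \(H^0(L_k(\gamma))\) of \(q\)--degree \(q\) is an
\(R\)--linear combination of dotted state surfaces, each of which is either nonorientable or
satisfies \(\chi(F_\sigma)-2d\geq q\).
\end{cor}

\begin{proof}[Proof of Theorem~\ref{Thm:Genus}]
Let \(o\) be the orientation of \(L=L_k(\gamma)\), and let \(\Sigma\subset B^4\) be an oriented
surface which realizes \(\chi_4(L)\). By Lemma~\ref{Lem:Lee}, the coefficient of \(z_o\) in
\([\Sigma]\) is nonzero. If we expand \([\Sigma]\) as in Corollary~\ref{Cor:Span}, the same must
be true of one of the dotted state surfaces which appear. Applying Lemma~\ref{Lem:Lee} again, we
see that this \(F_\sigma\) has an orientation with boundary \(o\). Since \(F_\sigma\) is embedded
in \(V\),
\[
\chi_4(L)=\chi(\Sigma)\leq\chi(F_\sigma)\leq\chi_V(\gamma).
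\]
The reverse inequality is Lemma~\ref{Lem:Embed}.

If \(\gamma\) is connected, we apply the same argument to a nontorsion element of \(q\)--degree
\(s(L)+1\). One of the state surfaces in its expansion is not torsion, so it is orientable, and
\(s(L)+1\leq\chi_V(\gamma)\). On the other hand, \([\Sigma]\) is not torsion, so
\(\chi_4(L)\leq s(L)+1\).
\end{proof}

\section{Surfaces in \(I\)--bundles}\label{Sec:Bundle}

To pass from handlebodies to other three-manifolds, we cap off state surfaces with the cores of
two-handles. This can create spheres, which make the Euler characteristic large without making
\(\chi_-\) small. We control them by summing over orientations in characteristic two.

\begin{proof}[Proof of Theorem~\ref{Thm:Bundle}]
If some nonempty union of components of \(\Sigma\) is null-homologous, we can discard it. So we
assume that there is no such union, and that \(\Sigma\) is nonempty.

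Write \(Y\) as the union of a handlebody \(V\) with two- and three-handles. Then \(X\) is the union
of the bundle \(W\) over \(V\) with four-dimensional two- and three-handles. After an isotopy,
\(\Sigma\) misses the three-handles and meets the two-handles in parallel copies of their cores. We
can move these copies into the zero section. Thus \(\Sigma\) is the union of a surface
\(\Sigma_0\subset W\) with core disks \(E_1,\ldots,E_r\subset Y\), and
\(\gamma=\partial\Sigma_0\) lies in \(\partial V\). It is null-homologous in \(V\). Since
\(H_2(W)=0\), the surface \(\Sigma_0\) has no closed components.

Orient the \(E_j\) as subsets of \(\Sigma\). For an orientation \(o\) of \(\gamma\), let \(b(o)\) be
the sum of those \(E_j\) on whose boundary \(o\) disagrees with the orientation of
\(\partial\Sigma_0\). We view \(b(o)\) as a cellular two-chain of \(Y\) with integer coefficients,
and call \(o\) \emph{admissible} if \(b(o)\) is a null-homologous cycle.

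Take \(\F=\Z/2\), choose \(k\) as in Proposition~\ref{Prop:Span}, and define
\[
\Phi:H^0(L_k(\gamma))\to\Z/2
\]
by setting \(h=1\) and adding the coefficients of \(z_o\) for all admissible \(o\). When \(h=1\), all
the units in Lemma~\ref{Lem:Lee} are equal to \(1\). So the value of \(\Phi\) on a surface is the
number, modulo two, of its orientations which are allowed by the dots and have admissible boundary.

By Lemma~\ref{Lem:Embed}, we can regard \(\Sigma_0\) as a surface in \(B^4\) bounded by
\(L_k(\gamma)\). An orientation \(\omega\) of \(\Sigma_0\) is obtained by reversing some components
of \(\Sigma\), and \(b(\partial\omega)\) represents the homology class of their union. Only the
original orientation has admissible boundary, so \(\Phi([\Sigma_0])=1\). By
Corollary~\ref{Cor:Span}, there is a state surface \(F_\sigma\), with \(d\) dots, on which
\(\Phi\neq0\) and for which
\begin{equation}\label{Eq:Dots}
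\chi(F_\sigma)-2d\geq\chi(\Sigma_0).
\end{equation}

Let \(F=F_\sigma\cup E_1\cup\cdots\cup E_r\). This is a closed embedded surface in \(Y\). Since
\(\Phi\neq0\), it has an orientation \(\omega\) which induces an admissible orientation \(o\) on
\(\gamma=\partial F_\sigma\). With this orientation, its homology class is that of
\(\sum E_j-2b(o)\), which is the class of \(\Sigma\).

We claim that every sphere in \(F\) carries a dot. Suppose that \(S\) is a sphere which does not.
Reversing \(S\) is a free involution on the orientations allowed by the dots. It changes \(b\) by
a cycle representing \(\pm[S]\), and \([S]=0\) because \(Y\) is irreducible. So the involution
preserves admissibility, and \(\Phi\) vanishes, which is a contradiction.

Thus \(F\) contains at most \(d\) spheres. Adding \(r\) to both sides of \eqref{Eq:Dots}, we get
\[
-\chi_-(F)\geq\chi(F)-2d\geq\chi(\Sigma)\geq-\chi_-(\Sigma).\qedhere
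\]
\end{proof}

\section{Examples}\label{Sec:Examples}

For the rest of the paper, \(V\) is the nonorientable handlebody of genus two. It is convenient to
build it by gluing two balls along three pairs of disks. We call the images of these disks
\(\Delta_1,\Delta_2,\Delta_3\), and put \(\delta_j=\partial\Delta_j\). The boundary
\(N=\partial V\) is the closed nonorientable surface with \(\chi(N)=-2\). The curves \(\delta_j\)
cut it into two pairs of pants.

\subsection{Orienting curves}
We say that a two-sided simple closed curve \(\gamma\subset N\) is \emph{orienting} if the surface
\(G\) obtained by cutting \(N\) along \(\gamma\) is connected and orientable. In this case, \(G\) is
a twice-punctured torus. Conversely, \(N\) can be obtained from a twice-punctured torus by gluing
its boundary circles, so orienting curves exist. They are permuted by the diffeomorphisms of \(N\).

\begin{lem}\label{Lem:Even}
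An orienting curve \(\gamma\) is nonzero in \(H_1(N;\Z/2)\) and null-homologous in \(V\). If
\(p>0\) is even, then \(\chi_V(p\gamma)\geq-p\).
\end{lem}

\begin{proof}
The first statement holds because \(\gamma\) is nonseparating. Since \(N\) is not orientable, the
two boundary circles of \(G\) induce the same orientation on \(\gamma\). Thus \(2[\gamma]=0\), and
as \(H_1(V)\) is torsion free, \([\gamma]=0\) in \(V\).

Group the \(p\) copies of \(\gamma\) into \(p/2\) pairs which bound nested annuli in \(N\). The
complements of these annuli are nested copies of \(G\). Pushing their interiors into \(V\), with
larger copies pushed deeper, we get an embedded oriented surface with boundary \(p\gamma\) and Euler
characteristic \(-p\).
\end{proof}

\subsection{Surfaces and meridians}
A simple closed curve in \(N\) is \emph{essential} if it does not bound a disk in \(N\). It is a
\emph{meridian} if it is essential and bounds a disk in \(V\). A \emph{chain of length \(r\)} is a
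sequence \(c_0,\ldots,c_r\) of essential curves, each of which can be isotoped to meet the next in at
most two points. For an essential curve \(c\), let \(d(c)\) be the smallest length of a chain from
\(c\) to a meridian.

\begin{lem}\label{Lem:Distance}
Let \(F\subset V\) be a connected, properly embedded surface, not necessarily orientable, such that
\([\partial F]\neq0\) in \(H_1(N;\Z/2)\). Then every essential component \(c\) of \(\partial F\)
satisfies \(d(c)\leq2-\chi(F)\).
\end{lem}

\begin{proof}
Make \(F\) transverse to \(\Delta=\Delta_1\cup\Delta_2\cup\Delta_3\). We induct on the number of
components of \(F\cap\Delta\). If there are none, \(c\) is disjoint from \(\delta_1\), and
\(d(c)\leq1\leq2-\chi(F)\).

Otherwise, choose a circle of \(F\cap\Delta\) which is innermost in \(\Delta\), or an outermost arc
if there are no circles. Surger \(F\) along the corresponding subdisk of \(\Delta\) to get a surface
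\(F'\). In the first case, \(\chi(F')=\chi(F)+2\) and \(\partial F'=\partial F\). In the second,
\(\chi(F')=\chi(F)+1\) and \(\partial F'\) is obtained from \(\partial F\) by a band move in \(N\).
Either way, \([\partial F']=[\partial F]\) modulo two. A component of \(\partial F'\) either equals
\(c\) or runs along \(c\) in at most two arcs, so it can be isotoped to meet \(c\) in at most two
points.

The surface \(F'\) has one or two components. Let \(F_1\) be one whose boundary is nonzero modulo
two. The induction hypothesis applies to \(F_1\), and \(\partial F_1\) has an essential component
\(c'\). If \(\chi(F_1)>\chi(F)\), then
\[
d(c)\leq d(c')+1\leq3-\chi(F_1)\leq2-\chi(F).
\]

If not, then \(\chi(F_1)=\chi(F)\), and \(F'\) has a second component \(F_2\). It is a sphere in the
first case and a disk in the second. If it is a sphere, \(c\) is a component of \(\partial F_1\), and
we are done. If it is a disk with essential boundary, then \(\partial F_2\) is a meridian, so
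\(d(c)\leq1\).

Finally, suppose \(\partial F_2\) bounds a disk in \(N\). We recover \(\partial F\) by joining
\(\partial F_2\) to a component of \(\partial F_1\) with a band. If the band lies outside the disk,
this component changes by an isotopy. If it lies inside, the component is inessential both before and
after. So \(c\) is isotopic to a component of \(\partial F_1\), and again we are done by induction.
\end{proof}

\subsection{Curves far from the meridians}

\begin{prop}\label{Prop:Far}
There are orienting curves \(\gamma\subset N\) with \(d(\gamma)\) arbitrarily large.
\end{prop}

We work in the orientation double cover \(\wt N\), which has genus three. If \(c\subset N\) is an
essential curve, we regard its full preimage \(\wt c\) as a measured lamination. Recall from
\cite{FLP} that the space \(\PML(\wt N)\) of projective measured laminations is compact, and that the
geometric intersection number \(i\) is continuous on measured laminations. If \(\lambda\) is the
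attracting lamination of a pseudo-Anosov map, then the iterates of any multicurve converge projectively
to \(\lambda\), and \(i(\lambda,\mu)=0\) only when \(\mu\) is a multiple of \(\lambda\).

Put \(x_j(\mu)=i(\mu,\wt\delta_j)\), and let \(U\subset\PML(\wt N)\) be the open set on which
\(x_1,x_2,x_3\) satisfy all three strict triangle inequalities. If a curve \(c\) forms no bigons with
\(\delta=\delta_1\cup\delta_2\cup\delta_3\), the same is true of the preimages, so
\(x_j(\wt c)=2\,|c\cap\delta_j|\).

\begin{lem}\label{Lem:Wave}
If \(m\) is a meridian, then \(\wt m\notin U\).
\end{lem}

\begin{proof}
Isotope \(m\) so that it forms no bigons with \(\delta\). If it misses \(\delta\), all the \(x_j\)
vanish. Otherwise, take a disk bounded by \(m\) and transverse to \(\Delta\), and consider an arc of
intersection which is outermost in this disk. It cuts off an arc of \(m\) which lies in one pair of
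pants and has both ends on the same boundary circle, say \(\delta_1\). As there are no bigons, this arc
separates \(\delta_2\) from \(\delta_3\). Every arc of \(m\) in this pair of pants with an end on
\(\delta_2\) or \(\delta_3\) must therefore have its other end on \(\delta_1\). Hence \(x_1>x_2+x_3\).
\end{proof}

\begin{lem}\label{Lem:pA}
There is a diffeomorphism \(\phi\) of \(N\) whose orientation-preserving lift is pseudo-Anosov, with
attracting lamination \(\lambda\in U\).
\end{lem}

\begin{proof}
In each pair of pants, draw three disjoint arcs, one joining each pair of boundary circles. Matching
corresponding arcs gives three closed curves in \(N\). If we exchange the two endpoints on one side of
\(\delta_1\) by a half twist, and do the same at \(\delta_2\), these merge into a single curve \(c\).
It meets each \(\delta_j\) twice, with no bigons, so it is essential and two-sided. It does not bound a
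M\"obius band, since the core of the band would have intersection number one with each \(\delta_j\),
and \(\delta\) is separating. Thus \(\wt c\) consists of two nonisotopic curves \(c_1\) and \(c_2\).
The Dehn twist \(T\) about \(c\) lifts to \(\wt T=T_{c_1}T_{c_2}^{-1}\).

The surface \(N\) admits a pseudo-Anosov map \(\phi_0\) \cite{Penner,LS}. Let \(\lambda_0\) be the
attracting lamination of its orientation-preserving lift. It is invariant under the deck
transformation, so \(i(\lambda_0,c_1)=i(\lambda_0,c_2)=a>0\). The standard estimate for intersection
numbers under a multitwist \cite[Lemma 4.2]{Ivanov} gives
\[
x_j(\wt T^{\,l}\lambda_0)=l\,a\,i(\wt c,\wt\delta_j)+O(1)=4al+O(1)
\]
as \(l\to\infty\). So \(\lambda=\wt T^{\,l}\lambda_0\) lies in \(U\) when \(l\) is large, and we can
take \(\phi=T^l\phi_0T^{-l}\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Far}]
Let \(\gamma_0\) be an orienting curve, and put \(\gamma_l=\phi^l(\gamma_0)\). Suppose that
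\(d(\gamma_l)\) is bounded. After passing to a subsequence, we have chains
\(\gamma_l=c^l_0,\ldots,c^l_r\) of a fixed length \(r\), where \(c_r^l\) is a meridian. Let \(\ell\)
denote length in a fixed hyperbolic metric on \(\wt N\). We may assume that
\(\wt c_j^{\,l}/\ell(\wt c_j^{\,l})\) converges to a lamination \(\mu_j\) for each \(j\).

We know that \(\mu_0\) is a multiple of \(\lambda\). Suppose the same is true of \(\mu_j\). Since
\(\lambda\) is not a multicurve, \(\ell(\wt c_j^{\,l})\to\infty\). The lengths
\(\ell(\wt c_{j+1}^{\,l})\) are bounded away from zero, and
\(i(\wt c_j^{\,l},\wt c_{j+1}^{\,l})\leq4\). It follows that \(i(\mu_j,\mu_{j+1})=0\), so
\(\mu_{j+1}\) is also a multiple of \(\lambda\). By induction, the preimages of the meridians
\(c_r^l\) converge projectively to \(\lambda\). As \(U\) is open, this contradicts
Lemma~\ref{Lem:Wave}.
\end{proof}

Combining the proposition with Lemma~\ref{Lem:Distance}, we get

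\begin{cor}\label{Cor:Odd}
For each \(M>0\), there is an orienting curve \(\gamma\) with the following property. Every connected,
properly embedded surface in \(V\) whose boundary is an odd number of parallel copies of \(\gamma\) has
\(\chi\leq-M\). In particular, \(\gamma\) is not a meridian, and \(\chi_V(p\gamma)\leq-M\) for all odd
\(p>0\).
\end{cor}

\begin{proof}
Choose \(\gamma\) with \(d(\gamma)\geq M+2\). For the last statement, note that a surface bounded by
\(p\gamma\) has no disk components, and that one of its components has an odd number of boundary
circles.
\end{proof}

\subsection{Cables}

\begin{proof}[Proof of Theorem~\ref{Thm:Cable}]
Let \(\gamma\) be given by Corollary~\ref{Cor:Odd} with \(M=3n\). Choose \(k\) so large that
Theorem~\ref{Thm:Genus} applies to \(p\gamma\) for all \(p\leq n\), and put \(K=L_k(\gamma)\). By that
theorem,
\[
-s(K)=2g_4(K)=1-\chi_V(\gamma)\geq2n.
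\]
By Lemma~\ref{Lem:Framing}, \(L_k(p\gamma)=K_{p,0}\). This link is related to \(K_{p,1}\) by \(p-1\)
oriented band moves.

Suppose \(p\) is even. By Lemmas~\ref{Lem:Even} and \ref{Lem:Embed}, which need no assumption on
\(k\), the link \(K_{p,0}\) bounds an oriented surface in \(B^4\) with \(\chi=-p\) and no closed
components. Attaching the bands, we get a connected surface with boundary \(K_{p,1}\) and
\(\chi=1-2p\). Its genus is \(p\).

Suppose \(p\leq n\) is odd. Attaching the bands to a minimal genus surface for \(K_{p,1}\) and applying
Theorem~\ref{Thm:Genus}, we find that
\[
2-p-2g_4(K_{p,1})\leq\chi_4(K_{p,0})=\chi_V(p\gamma)\leq-3n.
\]
Hence \(g_4(K_{p,1})\geq n\).
\end{proof}

\subsection{Closed surfaces}
We conclude by justifying the comment made after Theorem~\ref{Thm:Bundle}. Let \(\gamma\) be as in
Corollary~\ref{Cor:Odd}, and let \(T_0\) be a once-punctured torus. Form \(Y\) by gluing
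\(T_0\times I\) to \(V\), identifying \(\partial T_0\times I\) with an annular neighborhood \(A\) of
\(\gamma\). Since \(A\) is incompressible on both sides, \(Y\) is irreducible. The Mayer--Vietoris
sequence shows that \(H_2(Y)\cong H_1(A)\cong\Z\). Let \(\alpha\) be a generator.

The class \(2\alpha\) is represented by the union of \(G\) with two copies of \(T_0\), which has
\(\chi_-=4\). Now suppose \(F\subset Y\) represents \(\alpha\). After compressing along disks in \(A\),
which does not increase \(\chi_-\), we may assume that \(F\cap A\) consists of copies of \(\gamma\).
Their number is odd. None of the pieces into which \(A\) cuts \(F\) is a disk, and some piece in \(V\)
has an odd number of boundary circles. Therefore \(\chi_-(F)\geq M\). By Theorem~\ref{Thm:Bundle}, the
same bound holds for every smooth surface representing \(\alpha\) in the four-manifold \(X\).

\begin{thebibliography}{99}

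\bibitem{AF} M.~Asaeda and C.~Frohman, \emph{A note on the Bar-Natan skein module}, Internat. J. Math.
18 (2007).

\bibitem{BN05} D.~Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9
(2005).

\bibitem{BN07} D.~Bar-Natan, \emph{Fast Khovanov homology computations}, J. Knot Theory Ramifications 16
(2007).

\bibitem{BNM} D.~Bar-Natan and S.~Morrison, \emph{The Karoubi envelope and Lee's degeneration of
Khovanov homology}, Algebr. Geom. Topol. 6 (2006).

\bibitem{BFI} L.~Bartholdi, D.~Fialkovski, and S.~O.~Ivanov, \emph{On commutator length in free groups},
arXiv:1504.04261.

\bibitem{CH} T.~Cochran and S.~Harvey, \emph{The geometry of the knot concordance space}, Algebr. Geom.
Topol. 18 (2018).

\bibitem{DKMPS} I.~Dai, S.~Kang, A.~Mallick, J.~Park, and M.~Stoffregen, \emph{The \((2,1)\)-cable of the
figure-eight knot is not smoothly slice}, Invent. Math. 238 (2024).

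\bibitem{DGR} N.~Dunfield, S.~Gukov, and J.~Rasmussen, \emph{The superpolynomial for knot homologies},
Experiment. Math. 15 (2006).

\bibitem{FLP} A.~Fathi, F.~Laudenbach, and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces},
Ast\'erisque 66--67 (1979).

\bibitem{Gabai} D.~Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18
(1983).

\bibitem{GS} R.~Gompf and A.~Stipsicz, \emph{4-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer.
Math. Soc., 1999.

\bibitem{Hartshorn} K.~Hartshorn, \emph{Heegaard splittings of Haken manifolds have bounded distance},
Pacific J. Math. 204 (2002).

\bibitem{Hedden} M.~Hedden, \emph{On knot Floer homology and cabling II}, Int. Math. Res. Not. (2009).

\bibitem{HO} M.~Hedden and P.~Ording, \emph{The Ozsv\'ath--Szab\'o and Rasmussen concordance invariants
are not equal}, Amer. J. Math. 130 (2008).

\bibitem{Hempel} J.~Hempel, \emph{3-manifolds as viewed from the curve complex}, Topology 40 (2001).

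\bibitem{HRW} M.~Hogancamp, D.~Rose, and P.~Wedrich, \emph{Bordered invariants from Khovanov homology},
preprint, 2024.

\bibitem{Ivanov} N.~V.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr.
115, Amer. Math. Soc., 1992.

\bibitem{Kh} M.~Khovanov, \emph{A categorification of the Jones polynomial}, Duke Math. J. 101 (2000).

\bibitem{KR} M.~Khovanov and L.~Rozansky, \emph{Matrix factorizations and link homology II}, Geom. Topol.
12 (2008).

\bibitem{Kob} T.~Kobayashi, \emph{Heights of simple loops and pseudo-Anosov homeomorphisms}, Contemp.
Math. 78 (1988).

\bibitem{Kron} P.~Kronheimer, \emph{Minimal genus in \(S^1\times M^3\)}, Invent. Math. 135 (1999).

\bibitem{Lee} E.~S.~Lee, \emph{An endomorphism of the Khovanov invariant}, Adv. Math. 197 (2005).

\bibitem{LZ} L.~Lewark and C.~Zibrowius, \emph{Rasmussen invariants of Whitehead doubles and other
satellites}, arXiv:2208.13612.

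\bibitem{LS} L.~Liechti and B.~Strenner, \emph{Minimal pseudo-Anosov stretch factors on nonoriented
surfaces}, Algebr. Geom. Topol. 20 (2020).

\bibitem{MTV} M.~Mackaay, P.~Turner, and P.~Vaz, \emph{A remark on Rasmussen's invariant of knots}, J.
Knot Theory Ramifications 16 (2007).

\bibitem{MMSW} C.~Manolescu, M.~Marengon, S.~Sarkar, and M.~Willis, \emph{A generalization of Rasmussen's
invariant, with applications to surfaces in some four-manifolds}, Duke Math. J. 172 (2023).

\bibitem{MWW} C.~Manolescu, K.~Walker, and P.~Wedrich, \emph{Skein lasagna modules and handle
decompositions}, Adv. Math. 425 (2023).

\bibitem{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Knot Floer homology and the four-ball genus}, Geom. Topol.
7 (2003).

\bibitem{Penner} R.~Penner, \emph{A construction of pseudo-Anosov homeomorphisms}, Trans. Amer. Math. Soc.
310 (1988).

\bibitem{Ras10} J.~Rasmussen, \emph{Khovanov homology and the slice genus}, Invent. Math. 182 (2010).

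\bibitem{Ras15} J.~Rasmussen, \emph{Some differentials on Khovanov--Rozansky homology}, Geom. Topol. 19
(2015).

\bibitem{RW} Q.~Ren and M.~Willis, \emph{Khovanov homology and exotic 4-manifolds}, arXiv:2402.10452.

\bibitem{Roz} L.~Rozansky, \emph{A categorification of the stable \(SU(2)\) Witten--Reshetikhin--Turaev
invariant of links in \(S^2\times S^1\)}, arXiv:1011.1958.

\bibitem{Turner} P.~Turner, \emph{Calculating Bar-Natan's characteristic two Khovanov homology}, J. Knot
Theory Ramifications 15 (2006).

\bibitem{VC} C.~Van Cott, \emph{Ozsv\'ath--Szab\'o and Rasmussen invariants of cable knots}, Algebr. Geom.
Topol. 10 (2010).

\bibitem{Willis} M.~Willis, \emph{Khovanov homology for links in \(\#^r(S^2\times S^1)\)}, Michigan Math.
J. 70 (2021).

\end{thebibliography}

\end{document}
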